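\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[bookmarksnumbered]{hyperref}

\title{Rational failure of the telescope conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\LC}{LC}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LT}{L_{T(n)}}
\newcommand{\LK}{L_{K(n)}}
\newcommand{\co}{\colon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\begin{abstract}
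\noindent
We show that the telescope conjecture fails rationally at every prime and every height $n \geqslant 2$. More precisely, there is a simply connected space of finite type for which the map from the $T(n)$-localisation to the $K(n)$-localisation of its suspension spectrum has an infinite-dimensional kernel on $K(i)$-homology, in every degree and for every $0 \leqslant i < n$. The proof needs no calculation: it combines the failure of the telescope conjecture with the commutative ring structure on the endomorphisms of the acyclicisation of the sphere. We then show that the rational failure occurs for an explicit Eilenberg--Mac Lane space, and that it is not confined to nilpotent elements of commutative ring spectra. Whether it occurs for the sphere itself remains open.
\end{abstract}

\maketitle

\section*{Introduction}

There are two ways to isolate the part of a spectrum that lies at a single chromatic height $n$. One can localise at the telescope $T(n)$ of a $v_n$-self map, which records $v_n$-periodic homotopy groups, or at the Morava $K$-theory $K(n)$, which is far easier to compute with. Ravenel's \emph{telescope conjecture} \cite{Rav84} predicted that the comparison map
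\[
c_X \co \LT X \longrightarrow \LK X
\]
is always an equivalence. This holds at height one by work of Mahowald \cite{Mah81} and Miller \cite{Mil81}. Burklund, Hahn, Levy and Schlank \cite{BHLS23} disproved it at all primes and all heights $n \geqslant 2$.

Both localisations involve a completion, and completion creates information at heights below $n$. On the $K(n)$-local side this information is the subject of the chromatic splitting conjecture, and its rational part was computed for the sphere by Barthel, Schlank, Stapleton and Weinstein \cite{BSSW24}. One can therefore ask whether some of the telescope conjecture survives: is $c_X$ a rational equivalence, or a $K(i)$-equivalence for some $i<n$? A counterexample which is detected after smashing with a finite complex of type $n$ gives no immediate answer, since that complex is acyclic for all of these theories. The closest earlier result that we know of is in \cite[Section 7]{BHLS23}. There, for $n=2$ and $p \geqslant 7$, a calculation of topological cyclic homology shows that $c_X$ is not a rational equivalence when $X$ is the algebraic $K$-theory of the $K(1)$-local sphere.

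In this paper we give a negative answer for every prime, every $n \geqslant 2$ and every $0 \leqslant i<n$. A single spectrum $X$ works for all $i$ at once, and it can be chosen to be the suspension spectrum of a simply connected space of finite type. The kernel of $K(i)_*(c_X)$ is then infinite-dimensional in each degree.

Our method is to study the acyclic objects of the localisation instead of the local ones. The fibre $I$ of $c_\sph$ is an idempotent ideal of the $T(n)$-local sphere. It has no unit, but its endomorphisms form a non-zero $T(n)$-local \emph{commutative} ring spectrum. By a theorem of Hahn, such a ring is visible at all lower heights. Since phantom maps out of $I$ compose to zero, this fact descends to finite complexes. We obtain maps of finite spectra which vanish $K(n)$-locally, but whose smash powers survive $T(n)$-locally after multiplication by arbitrarily large powers of $p$ or of $v_i$. An infinite sum of these maps gives the classes we want.

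The argument applies to other idempotent ideals as well. Using the one which governs cyclotomic completion, we find that $c_X$ is not a rational equivalence for the Eilenberg--Mac Lane space $K(\bigoplus_k \Z/p^k,n)$. We also construct a $T(n)$-local commutative ring spectrum with a homotopy class which vanishes $K(n)$-locally and yet is not nilpotent, even rationally.

\bigskip
All of our examples are infinite complexes. We do not decide whether $c_\sph$ is a rational equivalence. For the sphere we prove only that the fibre of $c_\sph$ is not annihilated by any power of $p$.

\bigskip
We proceed as follows. Section \ref{sec:localisations} introduces the two localisations and describes the fibre of the comparison map. Section \ref{sec:techniques} collects what we need about nilpotence, phantom maps and completeness.

In Section \ref{sec:ideals} we define idempotent ideals and prove the non-vanishing theorem on which everything else rests. Section \ref{sec:lower} contains our main result, Theorem \ref{thm:main}.

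The last two sections give further examples. We treat Eilenberg--Mac Lane spaces in Section \ref{sec:em} and commutative ring spectra in Section \ref{sec:rings}, which ends with a discussion of the sphere.

\section{Telescopic and chromatic localisation}\label{sec:localisations}

Throughout, we fix a prime $p$ and a height $n \geqslant 2$, and work in the $\infty$-category of $p$-local spectra. We write $\sph$ for the sphere and $D$ for Spanier--Whitehead duality. Commutative ring spectra are $E_\infty$-rings. As usual $K(0)=H\Q$ and $K(\infty)=H\mathbb{F}_p$.

A finite spectrum $V$ has \textbf{type $i$} if $i$ is minimal with $K(i)_*V \neq 0$. By the periodicity theorem \cite{HopSmi98} it then has a \textbf{$v_i$-self map} $v \co \Sigma^d V \to V$, which induces an isomorphism on $K(i)$-homology. For $i=0$ we always take $V=\sph$ and $v=p$. The Bousfield class of the telescope $T(i)=v^{-1}V$ depends only on $i$.

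We write $L_i$ for localisation at the Johnson--Wilson theory $E(i)$, and $L_i^f$ for finite localisation away from the finite spectra of type greater than $i$. Both are smashing, see \cite[Theorem 7.5.6]{Rav92} and \cite{Mil92}. If $V$ has type $i$, then $L_i^f V \simeq v^{-1}V$. The corresponding \textbf{acyclicisations} are the fibres
\[
C_i X = \fib(X \to L_i X), \qquad C_i^f X = \fib(X \to L_i^f X).
\]

The category $\Sp_{T(n)}$ of $T(n)$-local spectra is symmetric monoidal under $X \otimes Y = \LT(X \wedge Y)$. The localisations of the finite spectra of type at least $n$ are compact in it and generate it. Every $K(n)$-local spectrum is $T(n)$-local, which gives the comparison map $c_X$.

\begin{theorem}[Burklund--Hahn--Levy--Schlank {\cite[Theorem A]{BHLS23}}]\label{thm:bhls}
There is a spectrum $X$ for which $c_X$ is not an equivalence.
\end{theorem}

The following description of the fibre is standard. The Bousfield class which measures the failure of the telescope conjecture is studied in \cite[Section 5]{HovPal99}.

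\begin{lemma}\label{lem:fibre}
Let $I = \LT C_n \sph$ and let $\varepsilon \co I \to \LT \sph$ be the canonical map.
\begin{enumerate}
\item The fibre of $c_X$ is $I \otimes X$. In particular, $I \neq 0$.
\item The map $\varepsilon \otimes I \co I \otimes I \to I$ is an equivalence.
\item There is a sequence $P_1 \to P_2 \to \cdots$ of finite spectra of type at least $n$, with compatible maps $P_k \to C_n\sph$, such that $\colim_k P_k \to C_n \sph$ is a $T(n)$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
The fibre of $L_n X \to \LK X$ is $E(n-1)$-local and hence $T(n)$-acyclic. So $\LT L_n X \simeq \LK X$. As $L_n$ is smashing, we have $C_n X \simeq C_n \sph \wedge X$ and $C_n\sph \wedge L_n \sph \simeq 0$. Together with Theorem \ref{thm:bhls} this gives (1) and (2).

By \cite[Chapter 8]{Rav92}, $L_n\sph$ is $E(n)$-nilpotent, so it is a retract of a finite stage of its $E(n)$-based Adams resolution. Hence $L_n\sph$ and $C_n \sph$ have countable homotopy groups, and $C_n\sph$ is the colimit of a sequence of finite spectra $G_k$. By \cite[Proposition 7.10]{HovStr99} we also have
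\begin{equation}\label{eq:moore}
C_{n-1}^f \sph \simeq \colim_k M_k
\end{equation}
for a sequence of finite spectra $M_k$ of type $n$. The map $C_{n-1}^f \sph \to \sph$ is a $T(n)$-equivalence, so we can take $P_k = M_k \wedge G_k$.
\end{proof}

\section{Some techniques from stable homotopy theory}\label{sec:techniques}

We begin with two consequences of the nilpotence theorem. The first is \cite[Theorem 3]{HopSmi98}. For the second, see \cite[Lemma 2.3]{LMMT24}.

\begin{theorem}[Hopkins--Smith]\label{thm:nilpotence}\leavevmode
\begin{enumerate}
\item Let $f \co V \to Y$ be a map with $V$ finite. If $K(j)_*f=0$ for all $0 \leqslant j \leqslant \infty$, then $f^{\wedge r}$ is null for some $r$.
\item A ring spectrum is $K(n)$-acyclic if and only if it is $T(n)$-acyclic.
\end{enumerate}
\end{theorem}

Commutativity links different heights. The next result is the main theorem of \cite{Hah16}. The case $i=0$ is due to Mathew, Naumann and Noel \cite{MNN15}, and a second proof is given in \cite{BSY22}.

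\begin{theorem}[Hahn]\label{thm:hahn}
A commutative ring spectrum which is $K(i)$-acyclic is also $K(i+1)$-acyclic.
\end{theorem}

\begin{corollary}\label{cor:allheights}
If $E$ is a non-zero $T(n)$-local commutative ring spectrum, then $1 \neq 0$ in $K(i)_*E$ for all $0 \leqslant i \leqslant n$. \qed
\end{corollary}

\bigskip
Let $B$ be a $T(n)$-local commutative ring spectrum. We write $\Mod_B$ for the category of $B$-modules in $\Sp_{T(n)}$. It has tensor product $\otimes_B$, function objects $F_B(-,-)$ and groups of homotopy classes $[-,-]_B$. The tensor product of a compact object and a dualisable object is compact.

\begin{definition}
A map $M \to N$ in $\Mod_B$ is \textbf{phantom} if its composite with every map from a compact object to $M$ is null.
\end{definition}

By duality, the tensor product of a phantom map with a finite spectrum is phantom. The next lemma is the easy case of the familiar fact that phantom maps of spectra compose to zero \cite{ChrStr98}.

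\begin{lemma}\label{lem:phantom}
Let $M$ be the colimit of a sequence of compact objects $Q_k$ of $\Mod_B$. If $f \co M \to M'$ and $f' \co M' \to M''$ are phantom, then $f'f$ is null.
\end{lemma}

\begin{proof}
There is an exact triangle
\[
\bigoplus_k Q_k \longrightarrow \bigoplus_k Q_k \longrightarrow M \longrightarrow \bigoplus_k \Sigma Q_k.
\]
The map $f$ vanishes on each $Q_k$, so it factors through $\bigoplus_k \Sigma Q_k$. This is a coproduct of compact objects, so $f'$ kills every map from it to $M'$.
\end{proof}

\bigskip
Finally, $T(n)$-local spectra are complete with respect to the self maps of lower height. This lets us form infinite sums.

\begin{lemma}\label{lem:sum}
Let $V$ be a finite spectrum of type $i<n$ with a $v_i$-self map $v$ of degree $d$. Put $V_j = \Sigma^{-jd}V$ and regard $v$ as a map $V_j \to V_{j+1}$. Let $Y$ be $T(n)$-local and let $x_j \in [V_j,Y]$ for $j \geqslant 0$. Then there is a unique sequence of classes $z_j \in [V_j,Y]$ with
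\[
z_j - z_{j+1} v = x_j \quad \text{for all } j \geqslant 0.
\]
\end{lemma}

\begin{proof}
The telescope $v^{-1}V$ is the cofibre of the self map $1-v$ of $\bigvee_j V_j$. It is $T(n)$-acyclic, so $1-v$ induces a bijection on $\prod_j [V_j,Y]$.
\end{proof}

We write $\sum_j x_j v^j$ for the class $z_0 \in [V,Y]$. By uniqueness, it is natural in $Y$, and it agrees with the ordinary sum when only finitely many $x_j$ are non-zero.

The case $i=0$ says that the homotopy groups of a $T(n)$-local spectrum are derived $p$-complete. We will use the following property of such groups \cite{Bha19}.

\begin{lemma}[Bhatt]\label{lem:bounded}
A derived $p$-complete abelian group in which every element has $p$-power order is annihilated by a single power of $p$.
\end{lemma}

\section{Idempotent ideals}\label{sec:ideals}

In this section we isolate the properties of $I$ listed in Lemma \ref{lem:fibre}. We attach a commutative ring spectrum to any object with these properties, and use it to show that such an object cannot be killed by a map which is visible at a height $i \leqslant n$. We fix a $T(n)$-local commutative ring spectrum $B$. Until Example \ref{ex:sphere}, tensor products of $B$-modules are taken over $B$.

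\begin{definition}
An \textbf{idempotent ideal} of $B$ is a map $\varepsilon \co A \to B$ in $\Mod_B$ such that $\varepsilon \otimes A \co A \otimes A \to A$ is an equivalence. A \textbf{presentation} of it is an equivalence $A \simeq \colim_k Q_k$ for a sequence of compact objects $Q_k$. We write $\varepsilon_k \co Q_k \to B$ for the restriction of $\varepsilon$.
\end{definition}

The next lemma is an instance of the relation between torsion and completion in \cite[Section 3.3]{HPS97} and \cite{DwyGre02}.

\begin{lemma}\label{lem:ring}
Let $\varepsilon \co A \to B$ be an idempotent ideal with $A \neq 0$. Then $E = F_B(A,B)$ is a non-zero $T(n)$-local commutative ring spectrum with unit $\varepsilon \in \pi_0 E$.
\end{lemma}

\begin{proof}
Let $U$ be the cofibre of $\varepsilon$. Then $U \otimes A \simeq 0$, so $U$ is an idempotent algebra. For every $B$-module $M$ there is a fibre sequence
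\[
F_B(U,M) \longrightarrow M \longrightarrow F_B(A,M).
\]
The first term is a $U$-module and is therefore killed by $A \otimes -$. The last term receives no non-zero map from an object which is killed by $A \otimes -$. Hence $F_B(A,-)$ is the Bousfield localisation of $\Mod_B$ at $A$.

The equivalences of this localisation are closed under tensoring with any object. It therefore takes $B$ to a commutative $B$-algebra whose unit is the localisation map, see \cite[Proposition 2.2.1.9]{Lur17}. Finally, $\varepsilon \neq 0$ because $\varepsilon \otimes A$ is an equivalence between non-zero objects.
\end{proof}

We can now prove the key result.

\begin{theorem}\label{thm:key}
Let $\varepsilon \co A \to B$ be a non-zero idempotent ideal with a presentation $A \simeq \colim_k Q_k$. Let $g \co W \to W'$ be a map of finite spectra such that $K(i)_*g \neq 0$ for some $0 \leqslant i \leqslant n$, and let $r \geqslant 1$. Then for some $k$ the map
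\[
g \otimes \varepsilon_k^{\otimes r} \co W \otimes Q_k^{\otimes r} \longrightarrow W' \otimes B
\]
is non-zero in $\Mod_B$.
\end{theorem}

\begin{proof}
Suppose that all of these maps are null. We first show that $g \otimes A$ is phantom. Since $\varepsilon^{\otimes r} \otimes A$ is an equivalence, the maps $W \otimes \varepsilon_k^{\otimes r} \otimes A$ give an equivalence
\[
\colim_k \bigl( W \otimes Q_k^{\otimes r} \otimes A \bigr) \simeq W \otimes A.
\]
A map from a compact object to $W \otimes A$ factors through a term of this sequence. The restriction of $g \otimes A$ to that term is $g \otimes \varepsilon_k^{\otimes r} \otimes A$, which is null.

It follows that $(g \wedge g) \otimes A$ is a composite of two phantom maps. Its source is the colimit of the compact objects $(W \wedge W) \otimes Q_k$, so it is null by Lemma \ref{lem:phantom}. Composing with $\varepsilon$, we see that $(g \wedge g) \otimes \varepsilon$ is null.

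Let $E=F_B(A,B)$. As $W$ and $W'$ are finite, there is an isomorphism
\[
\bigl[ (W \wedge W) \otimes A, \, (W' \wedge W') \otimes B \bigr]_B
\cong \pi_0 \bigl( (DW \wedge W')^{\wedge 2} \wedge E \bigr)
\]
which takes $(g \wedge g) \otimes \varepsilon$ to $g \wedge g \wedge 1$. Under the K\"unneth isomorphism, the Hurewicz image of this class in $K(i)$-homology is
\[
K(i)_*g \otimes K(i)_* g \otimes 1.
\]
The last factor is non-zero by Lemma \ref{lem:ring} and Corollary \ref{cor:allheights}. A tensor product of non-zero homogeneous elements over the graded field $K(i)_*$ is non-zero, so we have a contradiction.
\end{proof}

\begin{ex}\label{ex:sphere}
By Lemma \ref{lem:fibre}, $I$ is a non-zero idempotent ideal of $\LT\sph$, presented by the spectra $\LT P_k$. The map $\varepsilon_k$ is the localisation of the composite $P_k \to C_n\sph \to \sph$. This composite is $K(n)$-locally null, because $C_n \sph$ is $K(n)$-acyclic.
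\end{ex}

In this example the theorem becomes a statement about finite spectra.

\begin{corollary}\label{cor:finite}
Let $g$ be a map of finite spectra with $K(i)_*g \neq 0$ for some $0 \leqslant i \leqslant n$, and let $r \geqslant 1$. Then there are a finite spectrum $P$ of type $n$ and a map $f \co P \to \sph$ such that $\LK f$ is null and $\LT(g \wedge f^{\wedge r})$ is not null. \qed
\end{corollary}

\begin{corollary}\label{cor:exponent}
No power of $p$ is null on the fibre $I$ of $c_\sph$. Moreover, for every $e$ there is a finite spectrum $X$ of type $n$ such that $p^e$ does not annihilate the kernel of $\pi_0(c_X)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:key} to Example \ref{ex:sphere} with $g=p^e$ and $r=1$. We get $p^e \varepsilon_k \neq 0$ for some $k$. As $\varepsilon_k$ factors through $I$, the map $p^e$ is not null on $I$. The dual of $\varepsilon_k$ is the required class for $X=DP_k$.
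\end{proof}

\section{Failure at all lower heights}\label{sec:lower}

The spectra in Corollary \ref{cor:finite} have type $n$, so each of them is invisible at lower heights. In this section we add up infinitely many of these maps to obtain a class which is visible at a given height $i<n$.

\begin{proposition}\label{prop:class}
Let $V$ be a finite spectrum of type $i<n$ with a $v_i$-self map $v$ of degree $d$. There are a countable wedge $X$ of finite spectra of type $n$ and a map $y \co V \to \LT X$ with the following properties.
\begin{enumerate}
\item The composite $c_X \circ y$ is null.
\item For all $r \geqslant 1$ and $m \geqslant 0$, the composite
\[
\Sigma^{md} V^{\wedge r} \xrightarrow{\, v^m \wedge 1 \,} V^{\wedge r} \xrightarrow{\, y^{\wedge r} \,} (\LT X)^{\wedge r} \longrightarrow \LT (X^{\wedge r})
\]
is not null.
\item The map $K(i)_*y$ is non-zero.
\end{enumerate}
\end{proposition}

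\begin{proof}
For $j \geqslant 1$, the map $(v^{2j})^{\wedge j}$ induces an isomorphism between non-zero $K(i)$-homology groups. By Corollary \ref{cor:finite} we can choose a finite spectrum $F_j$ of type $n$ and a $K(n)$-locally null map $f_j \co F_j \to \sph$ such that
\begin{equation}\label{eq:choice}
\LT \bigl( (v^{2j} \wedge f_j)^{\wedge j} \bigr) \neq 0.
\end{equation}
With $V_j=\Sigma^{-jd}V$ as in Lemma \ref{lem:sum}, we put
\[
X_j = V_j \wedge DF_j, \qquad X = \bigvee_{j \geqslant 1} X_j.
\]
Let $x_0=0$, and for $j \geqslant 1$ let $x_j$ be the composite of $1 \wedge Df_j \co V_j \to X_j$ with $X_j \to \LT X$. We define
\[
y = \sum_j x_j v^j \co V \longrightarrow \LT X.
\]

Each $Df_j$ is $K(n)$-locally null, so $c_X \circ x_j = 0$ for all $j$. Naturality of the sum gives (1).

Naturality also shows that the projection $\LT X \to \LT X_j$ takes $y$ to the localisation of $v^j \wedge Df_j$. Suppose that the composite in (2) is null for some $r$ and $m$, and choose $j \geqslant \max(r,m)$. We project to $\LT(X_j^{\wedge r})$ and dualise the factors $DF_j$. This shows that
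\[
v^{j+m} \wedge (v^j)^{\wedge (r-1)} \wedge f_j^{\wedge r}
\]
is $T(n)$-locally null. Composing with further powers of $v$, the same is true of $(v^{2j} \wedge f_j)^{\wedge r}$. Since $r \leqslant j$, this contradicts \eqref{eq:choice}. So (2) holds.

For (3), write $Y = \LT X$ and suppose that $K(i)_*y=0$. Consider the composite
\[
y' \co V \longrightarrow Y \longrightarrow L_i^f \sph \wedge Y.
\]
Its source is $K(j)$-acyclic for $j<i$, and its target is $K(j)$-acyclic for $i < j \leqslant \infty$. Hence $K(j)_*y'=0$ for all $j$, and $(y')^{\wedge r}$ is null for some $r$ by Theorem \ref{thm:nilpotence}. Thus $y^{\wedge r}$ becomes null in $L_i^f\sph \wedge Y^{\wedge r}$. Now $L_i^f\sph \wedge DV$ is the telescope of $Dv$, so
\[
\bigl[ V^{\wedge r}, L_i^f \sph \wedge Y^{\wedge r} \bigr] \cong
\colim_m \bigl[ \Sigma^{md} V^{\wedge r}, Y^{\wedge r} \bigr],
\]
where the maps in the colimit are given by precomposition with $v \wedge 1$. Therefore $y^{\wedge r} \circ (v^m \wedge 1)$ is null for some $m$, which contradicts (2).
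\end{proof}

\begin{theorem}\label{thm:main}
Let $p$ be any prime and let $n \geqslant 2$. There is a simply connected CW-complex with finitely many cells in each dimension whose suspension spectrum $X$ has the following property. For all $0 \leqslant i < n$ and all $t \in \Z$, the kernel of
\[
K(i)_t \, \LT X \longrightarrow K(i)_t \, \LK X
\]
is an infinite-dimensional vector space over $K(i)_0$. In particular, $c_X$ is not a rational equivalence.
\end{theorem}

\begin{proof}
For each $0 \leqslant i<n$, choose a finite spectrum of type $i$ and let $X^{(i)}$ be the spectrum given by Proposition \ref{prop:class}. By parts (1) and (3), the comparison map of $X^{(i)}$ is not injective on $K(i)$-homology. Let
\[
X' = \bigvee_{0 \leqslant i<n} \ \bigvee_{s \in \Z} \ \bigvee_{l \geqslant 1} \Sigma^s X^{(i)}.
\]
Any finite wedge of the displayed summands is a retract of $X'$, and both localisations preserve finite wedges. So $X'$ has the stated property.

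The comparison map of $X'$ depends only on $\LT X'$. It remains to find a suspension spectrum of the required kind with the same $T(n)$-localisation. Write $X' = \bigvee_{a \geqslant 1} Z_a$, where each $Z_a$ is finite of type $n$. A $v_n$-self map of $Z_a$ has positive degree $d_a$ and is a $T(n)$-equivalence. For $N_a$ large, $\Sigma^{N_a d_a} Z_a$ is the suspension spectrum of a finite pointed complex $Y_a$ whose cells, apart from the base point, have dimension greater than $a$. The space $\bigvee_a Y_a$ is simply connected and of finite type, and
\[
\Sigma^\infty \bigvee_a Y_a \longrightarrow \bigvee_a Z_a = X'
\]
is a $T(n)$-equivalence.
\end{proof}

Passing to the fibre of $c_X$ gives the following.

\begin{corollary}
There is a $T(n)$-local spectrum $Z$ such that $K(n)_*Z=0$ and $K(i)_*Z \neq 0$ for all $0 \leqslant i<n$. \qed
\end{corollary}

\begin{rmk}
Theorem \ref{thm:bhls} has been used only to know that $I \neq 0$. So we have in fact shown that the telescope conjecture at height $n$ is equivalent to each of its apparently weaker forms, in which $c_X$ is only required to be a $K(i)$-equivalence for one fixed $i<n$ and all $X$. This is why no restriction on $p$ or $n$ appears, in contrast with the calculation of \cite[Section 7]{BHLS23}.
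\end{rmk}

\section{Eilenberg--Mac Lane spaces}\label{sec:em}

The space in Theorem \ref{thm:main} depends on many choices. In this section we give an explicit example of rational failure. For this we replace $I$ by an idempotent ideal whose finite approximations are built from three pieces each.

We recall the higher cyclotomic extensions of Carmeli, Schlank and Yanovski \cite{CSY24}. These are commutative algebras
\[
R_k = \sph_{T(n)}[\omega^{(n)}_{p^k}], \qquad k \geqslant 1,
\]
in $\Sp_{T(n)}$ with the following properties.
\begin{itemize}
\item The algebra $R_k$ is a direct factor of $\LT \Sigma^\infty_+ K(\Z/p^k,n)$.
\item It is a faithful Galois extension of $\LT\sph$ with group $(\Z/p^k)^\times$.
\item These extensions form a tower $R_1 \to R_2 \to \cdots$ with Galois group $\Z_p^\times$.
\end{itemize}
Let $R_\infty$ be the colimit of this tower in $\Sp_{T(n)}$. Localisation at $R_\infty$ is called \textbf{cyclotomic completion}. The counterexamples of \cite{BHLS23} fail to be cyclotomically complete, which gives the following sharper form of Theorem \ref{thm:bhls}.

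\begin{theorem}[Burklund--Hahn--Levy--Schlank {\cite[Section 6]{BHLS23}}]\label{thm:cyclotomic}
There is a non-zero $T(n)$-local spectrum $Z$ with $Z \otimes R_\infty \simeq 0$.
\end{theorem}

To treat all primes together we work over $B=R_2$. The element $\gamma = 1+p^2$ is a topological generator of $\Gamma = 1+p^2\Z_p \cong \Z_p$. For $k \geqslant 2$, the algebra $R_k$ is a Galois extension of $B$ whose group is the cyclic quotient $\Gamma_k$ of $\Gamma$ of order $p^{k-2}$. In particular it is a dualisable and self-dual $B$-module, see \cite[Section 6]{Rog08}. For $2 \leqslant k \leqslant \infty$ we put
\[
U_k = \fib(\gamma-1 \co R_k \to R_k), \qquad A_k = \fib(B \to U_k),
\]
and we write $A = A_\infty \simeq \colim_k A_k$.

The next lemma is a form of the fact that cyclotomic completion is smashing, which is due to Barthel, Carmeli, Schlank and Yanovski \cite{BCSY24}. We include a proof.

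\begin{lemma}\label{lem:cycideal}
The map $A \to B$ is a non-zero idempotent ideal, and $K(n)_*A=0$.
\end{lemma}

\begin{proof}
We first show that $A \otimes_B R_\infty \simeq 0$. Let $F$ be a finite spectrum of type $n$ and let $N = \pi_*(F \wedge R_\infty)$. This group is annihilated by some power $p^e$. The Galois condition identifies $R_k \otimes_B R_\infty$ with $\prod_{\Gamma_k} R_\infty$. Passing to the colimit gives
\[
\pi_*\bigl( F \wedge (R_\infty \otimes_B R_\infty) \bigr) \cong \LC(\Z_p,N),
\]
the group of locally constant functions. Here $\gamma$, acting on the first factor, acts by translation by $1$. The sequence
\[
0 \longrightarrow N \longrightarrow \LC(\Z_p,N) \xrightarrow{\, \gamma-1 \,} \LC(\Z_p,N) \longrightarrow 0
\]
is exact. Indeed, a translation-invariant locally constant function is constant. If $h$ has period $p^l$, then $a \mapsto \sum_{0 \leqslant b<a} h(b)$ has period $p^{l+e}$ and defines a preimage of $h$. Hence $R_\infty \to U_\infty \otimes_B R_\infty$ is an equivalence after smashing with $F$, and so is an equivalence. This proves the claim.

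As $U_\infty$ is the fibre of a self map of $R_\infty$, we get $A \otimes_B U_\infty \simeq 0$. So $A$ is an idempotent ideal. Let $Z$ be as in Theorem \ref{thm:cyclotomic}. Then $Z \otimes U_\infty \simeq 0$, so $Z \otimes A \simeq Z \otimes B$. This is non-zero because $B$ is faithful. Hence $A \neq 0$.

Finally, $B \otimes R_\infty$ is a finite product of copies of $R_\infty$, on each of which $B$ acts through an element of $(\Z/p^2)^\times$. Every such element lifts to an automorphism of $R_\infty$, so each copy is equivalent to $R_\infty$ as a $B$-module. Therefore
\[
A \otimes R_\infty \simeq A \otimes_B (B \otimes R_\infty) \simeq 0.
\]
The ring $K(n)_*R_\infty$ is the colimit of the rings $K(n)_*R_k$, which are non-zero by Theorem \ref{thm:nilpotence}. So it is non-zero, and the K\"unneth isomorphism gives $K(n)_*A=0$.
\end{proof}

\begin{theorem}\label{thm:em}
Let $p$ be any prime, let $n \geqslant 2$ and let
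\[
X = \Sigma^\infty_+ K\Bigl( \bigoplus_{k \geqslant 1} \Z/p^k, \, n \Bigr).
\]
Then the fibre of $c_X$ has a homotopy class of infinite order in degree $0$, $-1$ or $-2$. In particular, $c_X$ is not a rational equivalence.
\end{theorem}

\begin{proof}
The fibre is $I \otimes X$. Suppose that its homotopy groups in these three degrees are torsion. By Lemma \ref{lem:bounded} they are annihilated by a single power $p^e$. Each $R_k$ with $k$ finite is a retract of $\LT X$. Hence
\begin{equation}\label{eq:bound}
p^e \cdot \pi_t (I \otimes R_k) = 0 \quad \text{for } t = 0,-1,-2 \text{ and } 2 \leqslant k < \infty.
\end{equation}

For finite $k$ there are cofibre sequences of $B$-modules
\[
\Sigma^{-1} U_k \longrightarrow A_k \longrightarrow B, \qquad
\Sigma^{-2} R_k \longrightarrow \Sigma^{-1} U_k \longrightarrow \Sigma^{-1} R_k.
\]
As $R_k$ is self-dual over $B$, we have
\[
[\Sigma^t R_k, I \otimes B]_B \cong \pi_t(I \otimes R_k).
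\]
Since $B=R_2$, it follows from \eqref{eq:bound} that $p^{3e}$ annihilates $[A_k, I \otimes B]_B$ for every finite $k$.

By Lemma \ref{lem:cycideal}, $A$ is $K(n)$-acyclic, so $I \otimes A \to A$ is an equivalence. Thus $A \to B$ factors through $I \otimes B$ as a map of $B$-modules. We conclude that $p^{3e}$ annihilates each of the maps $A_k \to B$.

Let $M_k$ be as in \eqref{eq:moore}. The modules $A_k$ are dualisable, so the modules $M_k \otimes A_k$ are compact, and they form a presentation of $A$. The map $M_k \otimes A_k \to B$ factors through $A_k \to B$, so it too is annihilated by $p^{3e}$. This contradicts Theorem \ref{thm:key} for $g=p^{3e}$, $i=0$ and $r=1$.
\end{proof}

\section{Commutative ring spectra}\label{sec:rings}

By Theorem \ref{thm:nilpotence}, $K(n)$-localisation never kills a non-zero $T(n)$-local ring spectrum. One might therefore hope that on homotopy rings it only discards nilpotent elements. Part (2) of Proposition \ref{prop:class} shows that this is false, even after rationalising.

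\begin{theorem}\label{thm:ring}
Let $p$ be any prime and let $n \geqslant 2$. There are a $T(n)$-local commutative ring spectrum $R$ and an element
\[
y \in \ker \bigl( \pi_0 R \longrightarrow \pi_0 \LK R \bigr)
\]
whose image in $\Q \otimes \pi_0 R$ is not nilpotent.
\end{theorem}

\begin{proof}
Take $X$ and $y \in \pi_0 \LT X$ from Proposition \ref{prop:class} with $V=\sph$ and $v=p$. Let
\[
R = \LT \bigvee_{r \geqslant 0} (X^{\wedge r})_{h\Sigma_r}
\]
be the free $T(n)$-local commutative ring spectrum on $X$. We regard $y$ as an element of $\pi_0R$. It lies in the kernel by part (1) of the proposition.

The power $y^r$ lies in the retract $\LT (X^{\wedge r})_{h\Sigma_r}$ of $R$, and it is the image of $y^{\wedge r} \in \pi_0 \LT(X^{\wedge r})$. The composite
\[
X^{\wedge r} \longrightarrow (X^{\wedge r})_{h\Sigma_r} \longrightarrow X^{\wedge r}
\]
of the quotient map and the transfer is the sum of all permutations. Each permutation fixes $y^{\wedge r}$, because $y$ has degree zero. So the transfer takes $y^r$ to $r! \cdot y^{\wedge r}$. This class has infinite order by part (2) of the proposition. Hence $y^r$ has infinite order for every $r$.
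\end{proof}

\begin{corollary}
For this ring spectrum there is a homomorphism from $\pi_0 R$ to a field of characteristic zero which does not factor through $\pi_0 \LK R$.
\end{corollary}

\begin{proof}
Take a residue field of the non-zero ring $(\Q \otimes \pi_0 R)[y^{-1}]$.
\end{proof}

\begin{rmk}
We end with the case that we have not settled. The map $c_\sph$ is a rational equivalence if and only if the homotopy groups of $I$ are torsion. Our argument shows that the groups $[P,I]$ have unbounded exponent as $P$ ranges over the finite spectra. It gives no bound on the number of cells of $P$, so it does not rule out that some power of $p$ acts as zero on $\pi_*I$ without being null on $I$. To decide whether the rational $T(n)$-local sphere agrees with the answer of \cite{BSSW24}, one needs further information about the homotopy groups of $I$.
\end{rmk}

\end{document}
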